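\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\e}{\epsilon}
\newcommand{\dH}{\,d\mathcal H^2}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\loc}{{\rm loc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{On the minimality of non-radial singularities in nematic liquid crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the hyperbolic hedgehog minimizes the Oseen-Frank energy for all elastic constants with $k_1\leq k_2$, and slightly beyond. For $k_1=k_2$ and arbitrary $k_3$, we extend the theory of Brezis, Coron and Lieb: a homogeneous map of degree one is minimizing if and only if it solves a first order equation and satisfies a balance condition. No other degree occurs, up to sign, if $1/2\leq k_3/k_1\leq 2$. For $k_2$ close to $k_1$ and arbitrary $k_3$, we also obtain minimizing twisted hedgehogs. The proofs rest on a null Lagrangian built from the singularity itself. All these minimizers are quadratically stable modulo translations, which for the Dirichlet energy proves a conjecture of Bousquet and Lamy.
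\end{abstract}

\section{Introduction}

The elastic energy of a nematic director field $u\colon B_1\subset\R^3\to\S^2$ is the Oseen-Frank functional
\begin{align}\label{eq:Ek}
E_{\mathbf k}(u)=\int_{B_1}\Big(k_1(\dv u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2\Big)\,dx,
\end{align}
with positive splay, twist and bend constants $\mathbf k=(k_1,k_2,k_3)$. The basic models of point defects are the homogeneous maps
\begin{align*}
U(x)=g(x/|x|),\qquad g\colon\S^2\to\S^2,
\end{align*}
and we ask which of them are \emph{minimizers}, that is, minimize $E_{\mathbf k}$ in the set $H^1_U(B_1;\S^2)$ of maps in $H^1(B_1;\S^2)$ equal to $U$ on $\partial B_1$. The singular set of a minimizer has zero length \cite{HKL86}, so we only consider smooth $g$. Since $E_{\mathbf k}(-u)=E_{\mathbf k}(u)$, we may assume that $\deg g\geq0$. We call $U$ \emph{critical} if it solves the Euler-Lagrange equation in $\R^3\setminus\{0\}$.

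For equal constants, Brezis, Coron and Lieb \cite{BCL86} showed that the nonconstant homogeneous minimizers are exactly the maps $\pm Rx/|x|$ with $R\in SO(3)$. For unequal constants, the literature concentrates on the radial hedgehog $u_*(x)=x/|x|$. It is a minimizer if $k_1\leq k_2$ \cite{lin87,helein87,ou92}, and it is not if $k_1>k_2+k_3/8$ \cite{helein87}. Bousquet and Lamy \cite{BL26} recently proved that it remains one slightly beyond $k_1\leq k_2$.

Experiments also show hyperbolic and twisted hedgehogs, see e.g.~\cite{LT86,LPCS98}. For equal constants these correspond to rotations $R$ of angle $\pi$ and of intermediate angle. For unequal constants their profiles depend on $\mathbf k$, and to our knowledge no non-radial singularity has been shown to be minimizing when $k_1\neq k_3$. Nguyen \cite{nguyen} reduced the study of $O(2)$-equivariant homogeneous critical points to a first order ODE, and asked whether the resulting maps are minimizers.

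Throughout we set
\begin{align*}
\kappa=k_3/k_1,\qquad \e=\kappa-1\in(-1,\infty).
\end{align*}
In spherical coordinates $(r,\theta,\varphi)$, the \emph{hyperbolic hedgehog} is
\begin{align*}
u_{\rm hyp}=(-\sin\psi\cos\varphi,\,-\sin\psi\sin\varphi,\,\cos\psi),
\end{align*}
where $\psi=\psi(\theta)$ solves
\begin{align}\label{eq:hyp}
\psi'=\frac{\sin\psi}{\sin\theta\,\sqrt{1+\e\sin^2(\psi+\theta)}},\qquad\psi(\pi/2)=\pi/2.
\end{align}
This is the ODE of \cite{nguyen}, written for $-\psi$.

\begin{thm}\label{t:hyp}
For every $\kappa>0$ there exists $\delta>0$ such that, if $k_3=\kappa k_1$ and $k_2\geq(1-\delta)k_1$, then $u_{\rm hyp}$ is the unique minimizer of $E_{\mathbf k}$ for its own boundary values. In particular this holds whenever $k_1\leq k_2$.
\end{thm}

No symmetry is imposed on the competitors, and they may have any number of singularities.

Theorem~\ref{t:hyp} comes from a description of homogeneous minimizers in the two-constant model $k_1=k_2$. To each $n\in\S^2$ we attach a norm on $\R^3$ and its gradient,
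\begin{align*}
|y|_n=\sqrt{(y\cdot n)^2+\kappa|y\times n|^2},\qquad\xi(y,n)=\nabla_y|y|_n .
\end{align*}
We consider the first order equation
\begin{align}\label{eq:CR}
\partial_{\tau_2}g=|\omega|_{g(\omega)}\;g\times\partial_{\tau_1}g\qquad\text{at every }\omega\in\S^2,
\end{align}
where $(\tau_1,\tau_2)$ is a positive orthonormal basis of $T_\omega\S^2$ with $\tau_2\perp g(\omega)$, and the balance condition
\begin{align}\label{eq:bal}
\int_{\S^2}\xi(\omega,g(\omega))\,\det dg(\omega)\dH(\omega)=0.
\end{align}
For $\kappa=1$ these say that $g$ is conformal and that the measure $|\nabla g|^2\dH$ has its center of mass at the origin, as in \cite{BCL86}.

\begin{thm}\label{t:class}
Let $k_1=k_2$ and $k_3>0$. Let $g\colon\S^2\to\S^2$ be smooth and nonconstant, with $\deg g\geq0$, and let $U(x)=g(x/|x|)$.
\begin{enumerate}
\item[(i)] The map $U$ is critical if and only if $g$ solves \eqref{eq:CR}. In that case $\deg g\geq1$.
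\item[(ii)] If $\deg g=1$, then $U$ is a minimizer if and only if $g$ satisfies \eqref{eq:CR} and \eqref{eq:bal}. It is then the unique minimizer in $H^1_U(B_1;\S^2)$.
\item[(iii)] If $1/2\leq\kappa\leq2$ and $U$ is a minimizer, then $\deg g=1$.
\end{enumerate}
Moreover, for every $\kappa>0$ there is a smooth path $(u_\alpha)_{\alpha\in[0,\pi]}$ of axially symmetric homogeneous minimizers from $u_0=u_*$ to $u_\pi=u_{\rm hyp}$. On the equator, $u_\alpha$ coincides with the rotation of angle $\alpha$ about the vertical axis.
\end{thm}

Thus the continuum of minimizers of \cite{BCL86} survives for every value of the bend constant, although rotations of the target alone are no longer symmetries of the energy. A twisted minimizer survives also when $k_2$ moves away from $k_1$.

\begin{thm}\label{t:twist}
For every $\kappa>0$ there exists $\delta>0$ such that, if $k_3=\kappa k_1$ and $|k_2-k_1|\leq\delta k_1$, then $E_{\mathbf k}$ has an axially symmetric homogeneous minimizer $U$ of degree one with $U\cdot\curl U\not\equiv0$.
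\end{thm}

We leave the plane $k_1=k_2$ by means of a stability estimate. Competitors are always extended by $U$ outside $B_1$.

\begin{thm}\label{t:stab}
Let $U$ be one of the minimizers in Theorems~\ref{t:hyp}, \ref{t:class}(ii) or \ref{t:twist}. There exists $c_*>0$ such that, for all $u\in H^1_U(B_1;\S^2)$,
\begin{align}\label{eq:stab}
c_*\min_{a\in\R^3}\int_{\R^3}|\nabla u-\nabla U(\cdot-a)|^2\,dx\leq E_{\mathbf k}(u)-E_{\mathbf k}(U).
\end{align}
\end{thm}

For $U=u_*$ and equal constants this proves Conjecture~1.5 of \cite{BL26}, see Remark~\ref{r:conj}. The conjectured estimate was established there for competitors with one singularity.

The main idea extends Lin's proof \cite{lin87} of the minimality of $u_*$, which subtracts from the energy density the saddle-splay null Lagrangian $2u\cdot D$. Here $D$ is the Jacobian vector field of \cite{BCL86}. In fact $\Xi(u)\cdot D$ is a null Lagrangian, even across singularities, for \emph{every} smooth $\Xi\colon\S^2\to\R^3$ with zero mean. We take $\Xi(n)=\xi(g^{-1}(n),n)$. Condition \eqref{eq:bal} says that its mean vanishes, and \eqref{eq:CR} says that the resulting lower bound is attained by $U$. Lower bounds for the Oseen-Frank density in terms of $D$ were used by Giaquinta, Modica and Sou\v cek \cite{GMS90} to compute the energy of dipoles.

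\begin{rem}
For any $\mathbf k$, the only nonconstant $O(2)$-equivariant homogeneous maps that can be minimizers are $\pm u_*$ and $\pm u_{\rm hyp}$, see Remark~\ref{r:O2}. For $k_1\leq k_2$ they all are. This answers the question of \cite{nguyen} in that regime.
\end{rem}

\begin{rem}
We do not know whether Theorem~\ref{t:class}(iii) holds for all $\kappa$, nor whether every degree one solution of \eqref{eq:CR}--\eqref{eq:bal} is a rotated copy of some $u_\alpha$. The constants $\delta$ and $c_*$ are not explicit. We make no claim about the homogeneity of blow-up limits of general minimizers.
\end{rem}

\subsubsection*{Organization of the article}
The calibration and the maps $u_\alpha$ are constructed in \textsection\ref{s:cal}. The necessary conditions in Theorem~\ref{t:class} are the subject of \textsection\ref{s:nec}. Stability and uniqueness for $k_1=k_2$ are proved in \textsection\ref{s:stab}, and the case $k_1\neq k_2$ is treated in \textsection\ref{s:pert}.

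\section{A calibration for equal splay and twist constants}\label{s:cal}

From now on $\mathbf k=(1,1+\mu,\kappa)$, and $\mu=0$ until \textsection\ref{s:pert}. We write $(\nabla u)_{ij}=\partial_ju_i$ and $\omega=x/|x|$. For unit vector fields we have $|u\times\curl u|=|(\nabla u)u|$, and $(\dv u)^2+|\curl u|^2-|\nabla u|^2$ is a null Lagrangian. Up to a constant depending only on the boundary values, we therefore have
\begin{align}\label{eq:EW}
E_{\mathbf k}(u)=\int_{B_1}\Big(W(u,\nabla u)+\mu(u\cdot\curl u)^2\Big)dx,\quad W(n,P)=|P|^2+\e|Pn|^2 .
\end{align}

\subsection{An algebraic identity}

For $n\in\S^2$ and $P\in\R^{3\times3}$, define $D=D(n,P)\in\R^3$ by
\begin{align*}
D\cdot(a\times b)=n\cdot(Pa\times Pb)\qquad\forall a,b\in\R^3.
\end{align*}
Let $A=I+(\sqrt\kappa-1)\,n\otimes n$, so that $W(n,P)=|PA|^2$ and $|y|_n=\sqrt\kappa\,|A^{-1}y|$. Given $y\neq0$, choose a positive orthonormal basis $(b_1,b_2,b_3)$ with $b_3=A^{-1}y/|A^{-1}y|$, and set $X_i=Ab_i$. Then
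\begin{align}\label{eq:X}
X_3=\sqrt\kappa\,\frac{y}{|y|_n},\qquad X_1\times X_2=\sqrt\kappa\,A^{-1}b_3=\xi(y,n).
\end{align}

\begin{lem}\label{l:alg}
If $P^Tn=0$, then
\begin{align}\label{eq:sq}
W(n,P)-2\,\xi(y,n)\cdot D(n,P)=\kappa\frac{|Py|^2}{|y|_n^2}+|PX_2-n\times PX_1|^2 .
\end{align}
If moreover both sides vanish, the stress tensor $\Sigma=WI-P^T\partial_PW$ equals $2\,\xi\otimes D$. The left-hand side of \eqref{eq:sq} is nonnegative for all $P\in\R^{3\times3}$.
\end{lem}

\begin{proof}
We have $W=\sum_i|PX_i|^2$ and $\xi\cdot D=(n\times PX_1)\cdot PX_2$. This gives \eqref{eq:sq} and the last assertion.

Next, $\Sigma^Tv=Wv-2\sum_i(Pv\cdot PX_i)X_i$. If \eqref{eq:sq} vanishes, then $PX_3=0$, and $PX_1,PX_2$ are orthogonal with squared length $W/2$. So $\Sigma^T$ annihilates $X_1,X_2$ and maps $X_3$ to $WX_3$. The same is true of $2D\otimes\xi$, because $D$ is parallel to $X_3$ and $2\xi\cdot D=W$.
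\end{proof}

Take $y=\omega\in\S^2$. Projection along $\omega$ identifies the plane spanned by $X_1,X_2$ with $T_\omega\S^2$. Declaring $(X_1,X_2)$ to be a positive orthonormal basis defines a scalar product and a complex structure $j(\omega,n)$ on $T_\omega\S^2$. They do not depend on the choice of $(b_1,b_2)$ and are smooth in $(\omega,n)$.

If $\tau_2\perp n$ we can take $X_2=\tau_2$. Since $\xi\cdot\omega=|\omega|_n$, \eqref{eq:X} then shows that $X_1=|\omega|_n\tau_1$ modulo $\omega$. Hence \eqref{eq:CR} is equivalent to the vanishing of \eqref{eq:sq} for $(y,n,P)=(x,U,\nabla U)$. It is also equivalent to $g$ being holomorphic from $(\S^2,j(\cdot,g))$ to the standard sphere. In particular, nonconstant solutions have positive degree, and solutions of degree one are diffeomorphisms.

\subsection{Minimality of balanced solutions}

\begin{lem}\label{l:cal}
Let $g$ be a degree one solution of \eqref{eq:CR}--\eqref{eq:bal}, and set
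\begin{align*}
\Xi(n)=\xi(g^{-1}(n),n),\qquad q(n,P)=W(n,P)-2\,\Xi(n)\cdot D(n,P).
\end{align*}
Then $q\geq0$, $q(U,\nabla U)=0$, and for all $u\in H^1_U(B_1;\S^2)$,
\begin{align}\label{eq:cal}
E_{\mathbf k}(u)-E_{\mathbf k}(U)=\int_{\R^3}q(u,\nabla u)\,dx .
\end{align}
In particular $U$ is a minimizer.
\end{lem}

\begin{proof}
The first two claims follow from Lemma~\ref{l:alg}, as $g^{-1}(U(x))=x/|x|$.

By \eqref{eq:bal} and a change of variables, $\int_{\S^2}\Xi\dH=0$. So there are smooth one-forms $\varpi_1,\varpi_2,\varpi_3$ on $\S^2$ with $d\varpi_i=\Xi_i\,{\rm vol}_{\S^2}$. Extend them to $\R^3$ by pulling back under the radial projection and multiplying by a function in $C_c^\infty(\R^3\setminus\{0\})$ equal to one near $\S^2$. For maps $w\colon\R^3\to\R^3$, define $N$ by
\begin{align*}
N(w,\nabla w)\,dx=\sum_iw^*(d\varpi_i)\wedge dx_i .
\end{align*}
Then $N(n,\cdot)$ is a quadratic form whose coefficients belong to $C_c^\infty(\R^3)$, and $N(n,P)=\Xi(n)\cdot D(n,P)$ for $n\in\S^2$ and all $P$. By Stokes' theorem,
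\begin{align}\label{eq:null}
\int_{\R^3}\big(N(U+h,\nabla U+\nabla h)-N(U,\nabla U)\big)\,dx=0
\end{align}
for all $h\in C_c^\infty(\R^3\setminus\{0\};\R^3)$. The space $C_c^\infty(B_1\setminus\{0\})$ is dense in $H^1_0(B_1)$, so \eqref{eq:null} holds for $h=u-U$. Together with \eqref{eq:EW} this gives \eqref{eq:cal}.
\end{proof}

\subsection{Axially symmetric solutions}\label{ss:axi}

An axially symmetric field can be written
\begin{align}\label{eq:axi}
u=\big(\sin\psi\cos(\varphi+\beta),\,\sin\psi\sin(\varphi+\beta),\,\cos\psi\big),
\end{align}
with $\psi,\beta$ independent of $\varphi$. Denote its spherical components by $u_r,u_\theta,u_\varphi$, so that
\begin{align*}
u_\theta=\sin\psi\cos\beta\cos\theta-\cos\psi\sin\theta,\qquad u_\varphi=\sin\psi\sin\beta .
\end{align*}
We use the variables $\sigma=\ln\tan(\theta/2)$ and $G=\ln\tan(\psi/2)+i\beta$. Then $w=G+i\varphi$ represents $u$ in a holomorphic chart of the target. The equation
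\begin{align}\label{eq:hopf0}
\sum_i(\partial_{X_i}w)^2=\nabla w\cdot\nabla w+\e(u\cdot\nabla w)^2=0,
\end{align}
where the $X_i$ are evaluated at $(y,n)=(x,u(x))$, reads
\begin{align}\label{eq:hopf}
(r\sin\theta\,G_r)^2+G_\sigma^2-1+\e\big(u_r\,r\sin\theta\,G_r+u_\theta G_\sigma+iu_\varphi\big)^2=0 .
\end{align}
For homogeneous $u$, \eqref{eq:hopf0} says that $\partial_{X_2}w=\pm i\partial_{X_1}w$. Equation \eqref{eq:CR} corresponds to the orientation preserving root, which is
\begin{align}\label{eq:ode}
G_\sigma=\frac{\rho-i\e\,u_\theta u_\varphi}{1+\e u_\theta^2},\qquad\rho=|\omega|_u=\sqrt{1+\e(u_\theta^2+u_\varphi^2)} .
\end{align}

\begin{lem}\label{l:family}
The solution of \eqref{eq:ode} with $G(0)=i\alpha$ defines a smooth, odd, degree one solution $g_\alpha$ of \eqref{eq:CR}--\eqref{eq:bal}, which depends smoothly on $\alpha\in[0,\pi]$. The maps $u_\alpha(x)=g_\alpha(x/|x|)$ satisfy $u_0=u_*$ and $u_\pi=u_{\rm hyp}$. Moreover, $u_\alpha\cdot\curl u_\alpha\equiv0$ if and only if $\alpha\in\{0,\pi\}$.
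\end{lem}

\begin{proof}
The right-hand side of \eqref{eq:ode} is a smooth bounded function of $(\sigma,G)$, whose real part has a positive lower bound. So solutions are global, and $\sin\psi$ decays exponentially as $\sigma\to\pm\infty$. The same then holds for $u_\theta$, $u_\varphi$, $G_\sigma-1$, and for the derivatives of the right-hand side with respect to $G$. It follows that $G-\sigma$ has limits at $\pm\infty$, and that $g_\alpha$ is a Lipschitz homeomorphism of degree one, depending smoothly on $\alpha$.

In stereographic charts near a pole, \eqref{eq:CR} is a Beltrami equation $\partial_{\bar z}g=\nu(z,g)\,\partial_zg$ with $\nu$ smooth and $|\nu|<1$. Schauder estimates give smoothness at the poles, including smooth dependence on $\alpha$.

By uniqueness for \eqref{eq:ode} we have $G(-\sigma)=-\overline{G(\sigma)}$, that is, $g_\alpha(-\omega)=-g_\alpha(\omega)$. The integrand in \eqref{eq:bal} is then odd, so \eqref{eq:bal} holds.

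If $\alpha\in\{0,\pi\}$ then $\beta\equiv\alpha$, and \eqref{eq:ode} gives $\psi=\theta$ and \eqref{eq:hyp} respectively. These fields are meridional, so their curl is azimuthal and their twist vanishes. If $\alpha\in(0,\pi)$, the bound $|\beta_\sigma|\leq Ce^{-|\sigma|/C}|\sin\beta|$ shows that $\beta(-\infty)\in(0,\pi)$. The twist at the north pole is a positive multiple of $\sin\beta(-\infty)$, hence nonzero.
\end{proof}

Lemmas~\ref{l:cal} and \ref{l:family} prove the last statement of Theorem~\ref{t:class}. In view of \eqref{eq:EW}, they already show that $u_{\rm hyp}$ is a minimizer whenever $k_1\leq k_2$.

\section{Necessary conditions for minimality}\label{s:nec}

In this section we complete the proof of Theorem~\ref{t:class}, except for uniqueness, which is obtained in \textsection\ref{s:stab}.

\subsection{The first order equation and the balance condition}\label{ss:crit}

Theorem~\ref{t:class}(i) is an anisotropic version of the fact that harmonic maps $\S^2\to\S^2$ are holomorphic or antiholomorphic, and our argument is modelled on that of Eells and Wood \cite{EW76}. We use the following consequence of the Riemann-Roch theorem, see \cite{HLS97} or \cite[Theorem~C.1.10]{MS12}:
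\begin{itemize}
\item[(RR)] On a complex line bundle of degree at least $-1$ over a Riemann sphere, the sum of a Cauchy-Riemann operator and a smooth real-linear term of order zero is surjective.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:class}(i)]
A smooth unit field $u$ on $\R^3\setminus\{0\}$ satisfies $\dv D=0$ and $(\nabla u)D=0$. Hence $\xi(x,u)\cdot D=\dv(|x|_uD)$. By \eqref{eq:sq} with $y=x$, for variations compactly supported in $\R^3\setminus\{0\}$ we may replace $W$ by
\begin{align}\label{eq:Z}
\frac{\kappa}{|\omega|_u^2}|\partial_ru|^2+\frac12|Z|^2,\qquad Z=\nabla u+u\times(\nabla u\circ j).
\end{align}
Here $\nabla u$ is restricted to the span of $X_1,X_2$. This plane is identified with $T_\omega\S^2$, and carries the scalar product and the complex structure $j=j(\omega,u)$ defined above. The map $Z\colon T_\omega\S^2\to T_u\S^2$ is complex antilinear.

Let $Z_g$ denote $Z$ for $u=U$ and $r=1$, so that \eqref{eq:CR} means $Z_g=0$. In that case $U$ is clearly critical.

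Conversely, consider the variation $\chi(r)\zeta(\omega)$, where $\chi\in C_c^\infty(0,\infty)$ and $\zeta$ is a section of $g^*T\S^2$. The first term in \eqref{eq:Z} has zero first variation. That of the second has the form
\begin{align*}
r^{-2}\langle Z_g,\ \chi L_0\zeta+r\chi'M\zeta\rangle,\qquad L_0\zeta=\nabla\zeta+g\times(\nabla\zeta\circ j)+M_0\zeta,
\end{align*}
where $\nabla\zeta$ is the covariant derivative and $M,M_0$ are real-linear of order zero. The variations of $j$ and of the scalar product are included in $M_0$. After an orthogonal projection, we may assume that $M\zeta$ and $M_0\zeta$ are antilinear. Set $L_\gamma=L_0+\gamma M$. Since $\int r\chi'\,dr=-\int\chi\,dr$, criticality gives
\begin{align*}
\int_{\S^2}\langle Z_g,L_{-1}\zeta\rangle\dH=0\qquad\text{for all }\zeta .
\end{align*}
The bundle $g^*T\S^2$ has degree $2\deg g\geq0$, so $L_{-1}$ is surjective by (RR). Therefore $Z_g=0$.
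\end{proof}

The same computation identifies some Jacobi fields, that is, solutions of the linearized Euler-Lagrange equation. They will be needed in \textsection\ref{ss:twist}.

\begin{lem}\label{l:jac}
Let $g$ solve \eqref{eq:CR}, and let $\gamma\in\{0,-1\}$. Then $r^\gamma\zeta(\omega)$ is a Jacobi field at $U$ if and only if it solves the linearization of the equation $Z=0$, that is, $L_\gamma\zeta=0$.
\end{lem}

\begin{proof}
Evaluate the second variation of \eqref{eq:Z} on $r^\gamma\zeta$ and $\chi(r)\tilde\zeta$, and integrate by parts in $r$. The first term contributes a multiple of $\gamma(\gamma+1)=0$. The second gives
\begin{align*}
\int_0^\infty r^\gamma\chi\,dr\int_{\S^2}\langle L_\gamma\zeta,L_{-1-\gamma}\tilde\zeta\rangle\dH,
\end{align*}
and $L_{-1-\gamma}$ is surjective by (RR).
\end{proof}

\begin{proof}[Proof of the equivalence in Theorem~\ref{t:class}(ii)]
Sufficiency is Lemma~\ref{l:cal}. If $U$ is a minimizer, then \eqref{eq:CR} holds by (i). Inner variations along $\chi(|x|)e$, with $e\in\R^3$ and $\chi=1$ near the origin, give $\int_{\S^2}\Sigma\omega\dH=0$. By Lemma~\ref{l:alg} we have $\Sigma\omega=2\xi\,(D\cdot\omega)=2\xi\det dg$, and \eqref{eq:bal} follows.
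\end{proof}

\begin{rem}\label{r:O2}
Let $U$ be a nonconstant $O(2)$-equivariant homogeneous minimizer, for any value of $\mu$. It has no twist, so the twist term contributes neither to its Euler-Lagrange equation nor to its stress. Up to sign, $U$ therefore satisfies \eqref{eq:bal} and solves \eqref{eq:ode} with $\beta\equiv0$ or $\beta\equiv\pi$. In each case \eqref{eq:ode} is a scalar equation, whose solutions are ordered. For fixed $n$,
\begin{align*}
\partial_\theta\,\xi_3(\omega,n)=-\sin\theta\;e_\theta\cdot\big(\nabla_y^2|y|_n\big)_{y=\omega}\,e_\theta<0 .
\end{align*}
So $\int_{\S^2}\xi_3(g^{-1}(n),n)\dH(n)$ is strictly monotone along each ordered family, and vanishes only for the odd solution. Hence $\pm U\in\{u_*,u_{\rm hyp}\}$.
\end{rem}

\subsection{Exclusion of higher degrees}

We compare $U$ with maps in which the singularity is split into several points. If $g$ is a rotation, these maps are just translates of $U$, so the comparison loses nothing. Averaging over the center of a radial projection, as we do below, goes back to \cite{HKL88}.

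\begin{proof}[Proof of Theorem~\ref{t:class}(iii)]
\emph{Step 1: the comparison.} Let $\Phi(x)=|x|U(x)$. For a regular value $a\in\S^2$ of $g$, set
\begin{align*}
v_a=\frac{\Phi-a}{|\Phi-a|}\in H^1_\loc(\R^3;\S^2).
\end{align*}
Replacing $a$ by $\chi(x/R)a$, where $\chi\in C_c^\infty(B_2)$ equals one on $B_1$, gives a competitor for $U$ in $B_{2R}$. Its energy in $B_{2R}\setminus B_R$ is $R$ times a smooth function of $a/R$, whose linear part disappears when we average over $a$. By scaling, $U$ is a minimizer in every ball, and so
\begin{align}\label{eq:comp}
\liminf_{R\to\infty}\int_{B_R}\int_{\S^2}\big(W(v_a,\nabla v_a)-W(U,\nabla U)\big)\dH(a)\,dx\geq0 .
\end{align}

Fix $\omega$, let $n=g(\omega)$ and $F=\nabla\Phi(\omega)$, and define for $v\in\S^2$
\begin{align*}
f(v)=W\big(v,(I-v\otimes v)F\big)=|F|^2-|F^Tv|^2+\e\big(|Fv|^2-(v\cdot Fv)^2\big).
\end{align*}
Put $\Psi(z)=|z|^{-2}f(z/|z|)$. At $x=r\omega$ the integrand in \eqref{eq:comp} is $\Psi(rn-a)-\Psi(rn)$. With $b=a/r$, the contribution of the ray through $\omega$ converges, uniformly in $\omega$, to
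\begin{align*}
{\rm p.v.}\int_{\R^3}\frac{\Psi(n-b)-\Psi(n)}{|b|^4}\,db=-\pi^2(-\Delta)^{1/2}\Psi(n).
\end{align*}
For a spherical harmonic $Y_\ell$ of degree $\ell$, the formula for the Fourier transform of homogeneous functions \cite[Chapter~III, \textsection3]{stein} gives, away from the origin,
\begin{align*}
(-\Delta)^{1/2}\big(|z|^{-2}Y_\ell\big)=2\,\frac{\Gamma(\frac{\ell+3}2)\Gamma(\frac{\ell+1}2)}{\Gamma(\frac{\ell+2}2)\Gamma(\frac\ell2)}\,|z|^{-3}Y_\ell .
\end{align*}
For $\ell=0,2,4$ the multiplier is $\pi/4$ times $0$, $3$, $45/8$. Let $\mathcal D$ be the operator on $\S^2$ with the multipliers $0$, $3$, $45/8$. Then \eqref{eq:comp} becomes
\begin{align}\label{eq:Df}
\int_{\S^2}\mathcal Df(n)\dH(\omega)\leq0 .
\end{align}

\emph{Step 2: computation of the integrand.} With $(\tau_1,\tau_2)$ as in \eqref{eq:CR}, write $n=c\,\omega+s\,\tau_1$, and set $f_1=c\,\tau_1-s\,\omega$, $f_2=\tau_2$ and
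\begin{align*}
\rho=|\omega|_n=\sqrt{1+\e s^2},\qquad\partial_{\tau_1}g=\lambda_1f_1+\lambda_2f_2,\qquad\lambda=\lambda_1+i\lambda_2 .
\end{align*}
By \eqref{eq:CR} we have $\det dg=\rho|\lambda|^2$ and, in the basis $(f_1,f_2,n)$,
\begin{align*}
F=\begin{pmatrix}c\lambda_1&-\rho\lambda_2&s\lambda_1\\c\lambda_2&\rho\lambda_1&s\lambda_2\\-s&0&c\end{pmatrix}.
\end{align*}
On homogeneous polynomials, $\mathcal D=3-\frac12\Delta$ in degree two, and $\mathcal D=\frac{45}8-\frac3{16}\Delta-\frac1{64}\Delta^2$ in degree four. With $S=(\rho+c)\lambda_1$, we find at $v=n$
\begin{align*}
\mathcal D\big(|F|^2-|F^Tv|^2\big)&=(1+\rho^2)|\lambda|^2-2,\\
\mathcal D|Fv|^2&=(3s^2-1-\rho^2)|\lambda|^2+3c^2-1,\\
\mathcal D(v\cdot Fv)^2&=3c^2-cS-\tfrac14S^2-\tfrac12s^2|\lambda-1|^2-\tfrac18(\rho-c)^2|\lambda|^2 .
\end{align*}

We may add an exact form to the integrand in \eqref{eq:Df}. The smooth one-form $\varpi=\omega\cdot(g\times dg)$ and the function $c=\omega\cdot g$ satisfy
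\begin{align*}
(dc\wedge\varpi)(\tau_1,\tau_2)&=s^2\rho(\lambda_1-|\lambda|^2),\\
d\varpi(\tau_1,\tau_2)&=2c\rho|\lambda|^2-(1+c\rho)\lambda_1 .
\end{align*}
Let $H=\mathcal Df(n)+\e\,d(c\varpi)(\tau_1,\tau_2)$, so that $\int_{\S^2}H\dH\leq0$. Set $t=\rho-1$ and $m=(1-c)(1+2c)$, and note that $|m|\leq1+|c|$. Using $\e s^2=2t+t^2$ we obtain
\begin{align*}
H&=Q|\lambda|^2+\tfrac\e4(\rho+c)^2\lambda_1^2+\e\,t\,m\,\lambda_1-2-\tfrac\e2(1+c^2),\\
Q&=2+\tfrac{11}4t-\tfrac{37}8t^2-3t^3+\e\big(\tfrac14\rho(1-c)-\tfrac78t^2\big).
\end{align*}
It remains to find constants $\gamma_0,\gamma_1>0$ such that
\begin{align}\label{eq:H}
H\geq\gamma_0\,(\det dg-2)+\gamma_1|\lambda|^2 .
\end{align}
Indeed, integrating \eqref{eq:H} then gives $\deg g<2$.

\emph{Step 3: the case $0\leq\e\leq1$.} Here $0\leq t\leq5/12$. Since $1-c=\frac12s^2+\frac12(1-c)^2$,
\begin{align*}
Q-\tfrac32\rho\geq p_+(t)+\tfrac\e8(1-c)^2,\qquad p_+(t)=\tfrac12+\tfrac32t-\tfrac{41}8t^2-\tfrac{23}8t^3 .
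\end{align*}
The polynomial $p_+$ is concave on $[0,5/12]$ and positive at both endpoints. Let $Y=(1+c)^2+\frac12(1-c)^2$. Then $m^2\leq2Y$, and so
\begin{align*}
\tfrac\e4Y\lambda_1^2+\e\,t\,m\,\lambda_1\geq-2t^2\geq-t .
\end{align*}
Finally, $-2-\frac\e2(1+c^2)=-2-\e+\frac12\e s^2\geq-3+t$. Adding these estimates gives \eqref{eq:H} with $\gamma_0=3/2$.

\emph{Step 4: the case $-1/2\leq\e\leq0$.} Here $-3/10\leq t\leq0$. We take $\gamma_0=1-|\e|/8$. Since $m^2\leq\frac32(1+2c^2)$,
\begin{align*}
|t\,m\,\lambda_1|\leq\tfrac32t^2|\lambda|^2+\tfrac14(1+2c^2).
\end{align*}
Using also $\lambda_1^2\leq|\lambda|^2$, we get $H-\gamma_0(\det dg-2)\geq K|\lambda|^2$, where
\begin{align*}
K=1+\tfrac54t-\tfrac{39}8t^2-3t^3-|\e|\big(\tfrac58\rho+\tfrac14c\rho+\tfrac78t^2\big).
\end{align*}
Now $\frac14c\leq\frac12c^2+\frac1{32}$ and $|\e|c^2=\rho^2-\kappa\leq\rho^2-\frac12$. With $|\e|\leq\frac12$, this yields
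\begin{align*}
K\geq p_-(t)=\tfrac{27}{64}-\tfrac{21}{64}t-\tfrac{109}{16}t^2-\tfrac72t^3 .
\end{align*}
The polynomial $p_-$ is concave on $[-3/10,0]$, with $p_-(0)>0$ and $p_-(-3/10)=27/16000>0$. This proves \eqref{eq:H}.
\end{proof}

\section{Stability modulo translations}\label{s:stab}

Let $\dot H^1$ be the space of $h\in L^6(\R^3;\R^3)$ with $\|h\|:=\|\nabla h\|_{L^2}<\infty$. It contains $C_c^\infty(\R^3\setminus\{0\};\R^3)$ as a dense subspace, and Hardy's inequality reads $\int|h|^2/|x|^2\leq4\|h\|^2$. Integrals without a domain are over $\R^3$. For a homogeneous map $U$ we set $U^a=U(\cdot-a)$ and
\begin{align*}
\mathcal X(U)=\{u\in U+\dot H^1\colon|u|=1\text{ a.e.}\},\qquad d_U(u)=\inf_{a\in\R^3}\|u-U^a\| .
\end{align*}
By scaling,
\begin{align}\label{eq:transl}
\|U^a-U\|\leq C\,\|U\|_{C^2(\S^2)}\,|a|^{1/2}.
\end{align}
If $U|_{\S^2}$ is injective, scaling and compactness also give $\|U^a-U\|\geq|a|^{1/2}/C_U$, so the infimum $d_U(u)$ is attained. In that case \eqref{eq:stab} implies uniqueness, because $U^a=U$ outside $B_1$ forces $a=0$.

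\subsection{Maps with small bend}

Write $B(u)=(\nabla u)u$. The first lemma uses a kinetic formulation, in the spirit of those known for the eikonal equation \cite{BI17}.

\begin{lem}\label{l:rigid}
If $u\in\mathcal X(u_*)$ and $B(u)=0$, then $u=u_*^a$ for some $a\in\R^3$.
\end{lem}

\begin{proof}
Let $P=\nabla u$, $\Pi=I-u\otimes u$ and $\ell=\frac12\dv u$. The matrix $P$ annihilates $u$ and maps $u^\perp$ into itself. By the Cayley-Hamilton theorem, $(\tr P)P-P^2=J\Pi$, where $J=\det(P|_{u^\perp})$. Every $H^1_\loc$ map satisfies, in distributions,
\begin{align*}
\partial_k(u_k\partial_ju_i)-\partial_j(u_k\partial_ku_i)=\big((\tr P)P-P^2\big)_{ij}.
\end{align*}
Hence $\dv(P_{ij}u)=J\Pi_{ij}$ and, taking the trace, $\dv(\ell u)=J$. These vector fields are in $L^2_\loc$ with divergence in $L^1_\loc$, so the product rule with a factor in $H^1_\loc\cap L^\infty$ applies. As $u\cdot\nabla\Pi=0$, we find that each entry $f$ of $P-\ell\Pi$ satisfies $\dv(fu)=0$.

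Test this equation with $\Theta(x,u(x))$, where $\Theta\in C^1_c(\R^3\times\S^2)$. Since $B(u)=0$,
\begin{align*}
\int f\;u\cdot(\nabla_x\Theta)(x,u)\,dx=0 .
\end{align*}
So the measure $\nu=({\rm id},u)_\#(f\,dx)$ is invariant under the flow $(x,n)\mapsto(x+tn,n)$. The same holds for its total variation $|\nu|=({\rm id},u)_\#(|f|\,dx)$.

The images of $B_R\times\S^2$ at times $-2R,-4R,\ldots$ are disjoint and contained in $\{x\cdot n<0\}$. This set has finite $|\nu|$-measure. Indeed, $\{u\cdot u_*<0\}\subset\{|u-u_*|>1\}$ has finite volume, and $|f|\leq C|\nabla(u-u_*)|+C/|x|$ is integrable on sets of finite volume. It follows that $|\nu|(B_R\times\S^2)=0$ for all $R$. Hence $\nabla u=\ell\Pi$ and $J=\ell^2$.

Since $\nabla u$ is symmetric,
\begin{align*}
2\partial_i\ell=\partial_j(\ell\Pi_{ij})=\partial_i\ell-\dv(u_i\ell u)=\partial_i\ell-\ell^2u_i .
\end{align*}
Thus $\ell\in W^{1,1}_\loc$, and the $\R^4$-valued map $V=(\ell,\ell x-u)$ satisfies $\partial_jV=-\ell u_jV$. As $|V|\geq(1+|x|^2)^{-1/2}$, the chain rule shows that $V/|V|$ is a constant $(v_0,v')$. Then $u=|V|(v_0x-v')$. Finally $v_0>0$, because $u-u_*\in L^6$, and we take $a=v'/v_0$.
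\end{proof}

\begin{lem}\label{l:bend}
For every $\eta>0$ there exists $C_\eta$ such that, if $u=u_*+h\in\mathcal X(u_*)$ and $\|h\|=d_{u_*}(u)$, then
\begin{align}\label{eq:bend}
\int\frac{|h|^2}{|x|^2}\,dx\leq\eta\|h\|^2+C_\eta\int|B(u)|^2\,dx .
\end{align}
\end{lem}

\begin{proof}
We start with an identity. Let $f=1-u\cdot u_*=|h|^2/2$. Since $B(u)\cdot u=0$, we have $u\cdot\nabla f=B(u)\cdot h-f(2-f)/|x|$, and therefore
\begin{align*}
\dv\Big(\frac{fu}{|x|}\Big)=\frac{B(u)\cdot h+f\dv h}{|x|}+\frac{2f^2-f}{|x|^2}.
\end{align*}
Here $|B(u)|\leq|\curl h|\in L^2$. As $f/|x|^2$ is integrable, integration produces no boundary terms at $0$ or at infinity, and
\begin{align}\label{eq:id}
\int\frac{|h|^2}{|x|^2}\,dx=\int\Big(\frac{2B(u)\cdot h+|h|^2\dv h}{|x|}+\frac{|h|^4}{|x|^2}\Big)dx .
\end{align}

Suppose that \eqref{eq:bend} fails, with $C_\eta=j$, for $u_j=u_*+h_j$. All terms scale in the same way under dilations, so we may assume $\|h_j\|=1$. Then $B(u_j)\to0$ in $L^2$ by Hardy's inequality. Along a subsequence, $h_j\to h$ weakly in $\dot H^1$ and almost everywhere, and $B(u_*+h)=0$. By Lemma~\ref{l:rigid}, $u_*+h$ is a translate of $u_*$. The assumption $\|h_j\|=d_{u_*}(u_j)$ thus gives $\|h_j\|^2\leq\|h_j-h\|^2$. Expanding the square and passing to the limit, we get $h=0$.

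By dominated convergence, $\int_{B_R}|h_j|^4/|x|^2\to0$ for every $R$. The integral over $\R^3\setminus B_R$ is at most $C\|h_j\|_{L^6}^4/R\leq C/R$. Hence $\int|h_j|^4/|x|^2\to0$. By the Cauchy-Schwarz inequality, the right-hand side of \eqref{eq:id} tends to zero along $(h_j)$. This is a contradiction, since the left-hand side exceeds $\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:stab} for $k_1=k_2$}

By \eqref{eq:cal}, it suffices to prove the following estimate.

\begin{lem}\label{l:stab}
In the setting of Lemma~\ref{l:cal}, there exists $c_*>0$ such that
\begin{align*}
\int q(u,\nabla u)\,dx\geq c_*\,d_U(u)^2\qquad\forall u\in\mathcal X(U).
\end{align*}
\end{lem}

\begin{proof}
Let $h=u-U$, $\hat u=g^{-1}\circ u$ and $\hat h=\hat u-u_*$. Since $g$ is a diffeomorphism, $|\hat h|\leq C|h|$ and $|\nabla\hat h|\leq C(|\nabla h|+|h|/|x|)$, and the same holds with $h$ and $\hat h$ exchanged. So $\hat u\in\mathcal X(u_*)$, and $\|\hat h\|$ is comparable to $\|h\|$. Both sides of the claimed inequality are invariant under translations of $u$, so we may assume $\|\hat h\|=d_{u_*}(\hat u)$.

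The first square in \eqref{eq:sq}, with $y=\hat u$, controls the bend of $\hat u$:
\begin{align*}
|B(\hat u)|^2\leq C|(\nabla u)\hat u|^2\leq Cq(u,\nabla u).
\end{align*}
By Lemma~\ref{l:bend}, for every $\eta>0$,
\begin{align}\label{eq:s1}
\int\frac{|h|^2}{|x|^2}\,dx\leq\eta\|h\|^2+C_\eta\int q(u,\nabla u)\,dx .
\end{align}

Next, $q(u,\cdot)$ is a nonnegative quadratic form. The function $n\mapsto q(n,\nabla U(x))$ is smooth, nonnegative, and vanishes at $U(x)$. Therefore
\begin{align}\label{eq:s2}
q(u,\nabla h)\leq2q(u,\nabla u)+2q(u,\nabla U)\leq2q(u,\nabla u)+C\frac{|h|^2}{|x|^2}.
\end{align}
Subtracting from \eqref{eq:null} its linearization at $h=0$ and using Taylor's formula, we obtain
\begin{align}\label{eq:s3}
\Big|\int N(U+h,\nabla h)\,dx\Big|\leq C\int\Big(\frac{|h||\nabla h|}{|x|}+\frac{|h|^2}{|x|^2}\Big)dx,
\end{align}
first for test functions and then, by density, on $\dot H^1$. We have $q=W-2N$ and $W(n,P)\geq\min(1,\kappa)|P|^2$. Hence \eqref{eq:s2}, \eqref{eq:s3} and Young's inequality give
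\begin{align*}
\|h\|^2\leq C\int q(u,\nabla u)\,dx+C\int\frac{|h|^2}{|x|^2}\,dx .
\end{align*}
We conclude by taking $\eta$ small in \eqref{eq:s1}.
\end{proof}

\begin{rem}\label{r:conj}
The conjecture of \cite{BL26} concerns $U=u_*$ and $\mathbf k=(1,1,1)$. It is stated with the integral in \eqref{eq:stab} restricted to $B_1$, and with $a\in B_1$. This form follows at once if the optimal $a$ in \eqref{eq:stab} lies in $B_1$. If $|a|\geq1$, then $\int_{\R^3\setminus B_1}|\nabla u_*-\nabla u_*^a|^2$ has a universal positive lower bound, coming from a small half-ball centered at $a$. So does the deficit $\mathcal E=E_{\mathbf k}(u)-E_{\mathbf k}(u_*)$, by \eqref{eq:stab}. Then $\int_{B_1}|\nabla u-\nabla u_*|^2\leq2\mathcal E+32\pi\leq C\mathcal E$, and the conjectured estimate holds with the center at the origin.
\end{rem}

\section{Different splay and twist constants}\label{s:pert}

We now let $\mathbf k=(1,1+\mu,\kappa)$, with $\kappa$ fixed, and prove Theorems~\ref{t:hyp} and \ref{t:twist} together with the remaining cases of Theorem~\ref{t:stab}.

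\subsection{Persistence of minimality}

\begin{lem}\label{l:pers}
There exists $\delta>0$ with the following property. Let $|\mu|\leq\delta$, and let $U$ be an odd homogeneous critical point of $E_{\mathbf k}$ with $\|U-u_\alpha\|_{C^2(\S^2)}\leq\delta$ for some $\alpha\in[0,\pi]$. Then $U$ satisfies \eqref{eq:stab}, and is the unique minimizer in $H^1_U(B_1;\S^2)$.
\end{lem}

\begin{proof}
By compactness we may fix $\alpha$. Let $V=u_\alpha$, and let $q$ be the density associated with $V$ in Lemma~\ref{l:cal}. It is even in $n$, because $g_\alpha$ is odd. Extend it to $n\in\R^3$ as a smooth family of nonnegative quadratic forms, even in $n$, and set
\begin{align*}
\widetilde W(u,\nabla u)=q(u,\nabla u)+\mu(u\cdot\curl u)^2 .
\end{align*}
On unit fields, $\widetilde W$ differs from the density in \eqref{eq:Ek} by null Lagrangians. So
\begin{align*}
\partial_n\widetilde W(U,\nabla U)-\dv\partial_P\widetilde W(U,\nabla U)=\Lambda U,
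\end{align*}
with $\Lambda$ homogeneous of degree $-2$. Define
\begin{align*}
e_U(h)=\widetilde W(U+h,\nabla U+\nabla h)-\widetilde W-\partial_n\widetilde W\cdot h-\partial_P\widetilde W:\nabla h-\tfrac12\Lambda|h|^2,
\end{align*}
where the omitted arguments are $(U,\nabla U)$. Define $e_{U^a}$ by translation.

\emph{Step 1.} We claim that, for all $u\in H^1_U(B_1;\S^2)$ and $a\in\R^3$,
\begin{align}\label{eq:rel}
E_{\mathbf k}(u)-E_{\mathbf k}(U)=\int e_{U^a}(u-U^a)\,dx .
\end{align}
Let $h=u-U^a$, so that $U^a\cdot h=-|h|^2/2$. Integrating by parts, for large $R$,
\begin{align*}
&\int_{B_R}\big(\widetilde W(u,\nabla u)-\widetilde W(U^a,\nabla U^a)-e_{U^a}(h)\big)\,dx\\
&\quad=\int_{\partial B_R}\big(\partial_P\widetilde W(U^a,\nabla U^a)\,\omega\big)\cdot(U-U^a)\dH\\
&\quad=\int_{\partial B_R}(\partial_P\widetilde W\,\omega)\cdot(\nabla U\,a)\dH+O(1/R).
\end{align*}
Moreover,
\begin{align*}
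\int_{B_R}\big(\widetilde W(U^a,\nabla U^a)-\widetilde W\big)\,dx=-\int_{\partial B_R}\widetilde W\,a\cdot\omega\dH+O(1/R).
\end{align*}
Since $U$ is odd, the last two surface integrals have odd integrands and vanish. Letting $R\to\infty$ gives \eqref{eq:rel}.

\emph{Step 2.} Choose $a$ realizing $d_U(u)$, and translate. It remains to bound $\int e_U(h)$ from below when $u=U+h\in\mathcal X(U)$ and $\|h\|=d_U(u)$.

Let $O(x)$ be the rotation of least angle mapping $U(x)$ to $V(x)$. It is homogeneous, and $\|O-I\|_{C^1(\S^2)}\leq C\delta$. Set $\tilde h=Oh$ and $\tilde u=Ou=V+\tilde h\in\mathcal X(V)$. By Hardy's inequality, $\|\tilde h-h\|\leq C\delta\|h\|$.

By Taylor's formula, $e_U(h)$ is a quadratic form in $(h/|x|,\nabla h)$. Its coefficients are smooth functions of the bounded quantities $\mu$, $h$, $U$, $|x|\nabla U$ and $|x|^2\nabla^2U$. For $\mu=0$ and $U=V$, the density $q$ vanishes at $(V,\nabla V)$ together with its first derivatives, so that $e_V(\tilde h)=q(\tilde u,\nabla\tilde u)$. Comparing coefficients and using Lemma~\ref{l:stab},
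\begin{align}\label{eq:p1}
\int e_U(h)\,dx\geq\int q(\tilde u,\nabla\tilde u)\,dx-C\delta\|h\|^2\geq c_*\,d_V(\tilde u)^2-C\delta\|h\|^2 .
\end{align}

Let $b$ realize $d_V(\tilde u)$. Then $|b|^{1/2}\leq C\|V^b-V\|\leq2C\|\tilde h\|$. We have
\begin{align*}
u-U^b=(\tilde u-V^b)+(h-\tilde h)+(U-V)-(U-V)^b .
\end{align*}
Applying \eqref{eq:transl} to $U-V$ gives $\|h\|\leq\|u-U^b\|\leq d_V(\tilde u)+C\delta\|h\|$. For small $\delta$, \eqref{eq:p1} then yields $\int e_U(h)\geq\frac12c_*\|h\|^2$. This is \eqref{eq:stab}. Uniqueness follows because $U|_{\S^2}$ is injective for small $\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:hyp}}

The map $u_{\rm hyp}=u_\pi$ is critical for $\mu=0$ and has no twist, so it is critical for every $\mu$. By Lemma~\ref{l:pers} it satisfies \eqref{eq:stab} for $\mu=-\delta$. Increasing $\mu$ adds to the energy a nonnegative term which vanishes at $u_{\rm hyp}$. Hence \eqref{eq:stab} holds for all $\mu\geq-\delta$.\qed

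\subsection{Proof of Theorem~\ref{t:twist}}\label{ss:twist}

By Lemmas~\ref{l:family} and \ref{l:pers}, it suffices to find, for small $\mu$, an odd and axially symmetric homogeneous critical point at $C^2(\S^2)$-distance $O(\mu)$ from some $u_\alpha$, with $\alpha$ in a fixed compact subset of $(0,\pi)$. We use a Lyapunov-Schmidt reduction along the path $(g_\alpha)$. All maps and sections below are odd and axially symmetric.

\emph{Step 1: kernel and cokernel.} For $\mu=0$, let $\mathcal J_\gamma\zeta$ be the restriction to $\S^2$ of the Jacobi operator at $u_\alpha$ applied to $r^\gamma\zeta$. This is an elliptic operator on $\S^2$. The linearization of the equation for homogeneous critical points is $\mathcal J_0$. Its $L^2(\S^2)$-adjoint is $\mathcal J_{-1}$, by the formula in the proof of Lemma~\ref{l:jac}.

By Lemma~\ref{l:jac}, for $\gamma\in\{0,-1\}$ the kernel of $\mathcal J_\gamma$ is found by linearizing $Z=0$. This is the same as linearizing \eqref{eq:hopf0}, because
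\begin{align*}
\sum_i(\partial_{X_i}w)^2=(\partial_{X_2}w-i\partial_{X_1}w)(\partial_{X_2}w+i\partial_{X_1}w)+(\partial_{X_3}w)^2,
\end{align*}
and at $u_\alpha$ the first factor and $\partial_{X_3}w$ vanish, while the second factor does not. Denote by $\mathsf F(\sigma,G)$ the right-hand side of \eqref{eq:ode}. For the variation $r^\gamma\eta(\sigma)$ of $G$, the linearization of \eqref{eq:hopf} is the real-linear ODE
\begin{align}\label{eq:lin}
\eta_\sigma=d_G\mathsf F[\eta]-\gamma\,\frac\e\rho\,u_r\sin\theta\,(u_\theta G_\sigma+iu_\varphi)\,\eta .
\end{align}
Its coefficients decay exponentially, so its solutions are bounded. They define Lipschitz sections, which are smooth by elliptic regularity. Oddness means $\eta(-\sigma)=-\overline{\eta(\sigma)}$, which for solutions amounts to $\eta(0)\in i\R$. So both kernels are one-dimensional. Let $\zeta_\alpha^{(\gamma)}$ be the generator with $\eta(0)=i$. It depends smoothly on $\alpha$, and $\zeta_\alpha^{(0)}=\partial_\alpha g_\alpha$.

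\emph{Step 2: the reduced equation.} We look for $g=(g_\alpha+\zeta)/|g_\alpha+\zeta|$, with $\zeta$ a $C^{2,1/2}$ section of $g_\alpha^*T\S^2$ which is $L^2$-orthogonal to $\zeta_\alpha^{(0)}$. We project the Euler-Lagrange equation onto $g_\alpha^*T\S^2$. By the implicit function theorem, it has a unique small solution modulo $\R\zeta_\alpha^{(-1)}$. This solution is continuous in $\alpha$, and $\zeta=O(\mu)$ uniformly.

Let $T_\alpha^{(\gamma)}$ be the variation of $u\cdot\curl u$ at $u_\alpha$ in the direction $r^\gamma\zeta_\alpha^{(\gamma)}$, evaluated at $r=1$. We pair the equation with $\zeta_\alpha^{(-1)}$, using the same radial integration by parts as in \textsection\ref{ss:crit}. For $\mu\neq0$, the remaining scalar equation becomes
\begin{align}\label{eq:red}
\mathcal R(\alpha)+O(\mu)=0,\qquad\mathcal R(\alpha)=\int_{\S^2}(u_\alpha\cdot\curl u_\alpha)\,T_\alpha^{(-1)}\dH .
\end{align}
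For $\alpha\in\{0,\pi\}$ we have $\mathcal R(\alpha)=0$ and $\mathcal R'(\alpha)=\int_{\S^2}T_\alpha^{(0)}T_\alpha^{(-1)}\dH$.

\emph{Step 3: signs at the endpoints.} For $\alpha\in\{0,\pi\}$, write $u_\alpha$ in the form \eqref{eq:axi} with $\beta=0$, allowing $\psi\in(-\pi,0)$ when $\alpha=\pi$. Set $c=u_r=\cos(\psi-\theta)$ and $s=u_\theta=\sin(\psi-\theta)$, and let primes denote $\theta$-derivatives. Equations \eqref{eq:ode} and \eqref{eq:lin} give $\eta=ib_\gamma$, where
\begin{align*}
\psi'=\frac{\sin\psi}{\rho\sin\theta},\qquad b_\gamma'=-\frac{\e s}\rho\Big(\psi'+\frac{\gamma c}\rho\Big)b_\gamma,\qquad b_\gamma(\pi/2)=1 .
\end{align*}
In particular $b_\gamma>0$. Linearizing the twist of \eqref{eq:axi} in the direction $\beta=r^\gamma b_\gamma$, we find
\begin{align*}
T_\alpha^{(\gamma)}&=b_\gamma\Big(\frac{\sin\psi\cos\psi}{\sin\theta}+\psi'\cos\theta\Big)+\sin\psi\,(c\,b_\gamma'-\gamma s\,b_\gamma)\\
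&=b_\gamma\psi'\Big(\rho\cos\psi+\cos\theta-\frac{\e cs}\rho\sin\psi-\gamma\frac{\kappa s}\rho\sin\theta\Big).
\end{align*}
For $\alpha=0$ this equals $2\cos\theta$ for both values of $\gamma$, so $\mathcal R'(0)>0$.

For $\alpha=\pi$ we use the relations $\cos\theta=c\cos\psi+s\sin\psi$, $\sin\theta=c\sin\psi-s\cos\psi$ and $\rho^2=c^2+\kappa s^2$. Away from the equator they give
\begin{align*}
T_\pi^{(0)}=b_0\psi'(\rho+c)\,\frac{(\psi'-1)\sin\theta}{s},\qquad T_\pi^{(-1)}=b_{-1}\psi'(\rho+c)\,\frac{\cos\theta}\rho .
\end{align*}
Here $\psi'<0$ and $\psi(\pi/2)=-\pi/2$. So $s=-\sin(|\psi|+\theta)$ has the sign of $-\cos\theta$, and $\rho>|c|$ where $s\neq0$. Hence $T_\pi^{(0)}T_\pi^{(-1)}>0$ almost everywhere, and $\mathcal R'(\pi)>0$.

Consequently $\mathcal R(\alpha_0)>0>\mathcal R(\pi-\alpha_0)$ for some small $\alpha_0>0$. By the intermediate value theorem, \eqref{eq:red} has a solution $\alpha\in[\alpha_0,\pi-\alpha_0]$ for every small $\mu\neq0$. For $\mu=0$, any $u_\alpha$ with $\alpha\in(0,\pi)$ will do.\qed

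\end{document}
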